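\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\providecommand{\C}{\mathbb C}
\providecommand{\Q}{\mathbb Q}
\providecommand{\R}{\mathbb R}
\providecommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\ba}{\mathbf a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\dens}{dens}
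\DeclareMathOperator{\meas}{meas}

\title{Birch's Theorem in $1.841^d$ Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula and the smooth Hasse
principle for every integral form of large degree $d$ whose singular locus
has codimension at least $1.841^d$. This lowers the base $2$ in Birch's
bound. The main step is an estimate on arbitrary small subsets of the minor
arcs, obtained by counting the restrictions of the form to parallel affine
subspaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[y_1,\ldots,y_n]$ be a form of degree $d$, and let $\rho$ be the
codimension of $\{\nabla F=0\}$ in $\C^n$. Thus $\rho=n$ if $F$ is
nonsingular. Given $w\in C_c^\infty(\R^n)$ and $\nu\in\Z$, put
$$R(X;\nu)=\sum_{y\in\Z^n,\ F(y)=\nu}w(y/X).$$
The singular series and singular integral are
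$$\mathfrak S(\nu)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}
S_{q,a}\,e(-a\nu/q),\qquad
\mathfrak J(t)=\int_\R I(\beta)e(-\beta t)\,d\beta,$$
where $S_{q,a}=q^{-n}\sum_{y\bmod q}e(aF(y)/q)$ and
$I(\beta)=\int w(y)e(\beta F(y))\,dy$.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ with the following property. If
$d\ge d_0$ and $\rho\ge1.841^d$, then $\mathfrak S$ and $\mathfrak J$
converge absolutely and, uniformly in $\nu$,
$$R(X;\nu)=\mathfrak S(\nu)\,\mathfrak J(\nu/X^d)\,X^{n-d}+O(X^{n-d-1}).$$
\end{theorem}

Birch \cite{Birch} obtained an asymptotic formula when $\rho>(d-1)2^d$. The
factor $2^d$ comes from Weyl differencing, in which each lowering of the
degree costs a square root. Theorem \ref{thm:main} improves on it
exponentially, with no assumption on the shape of $F$. In particular, we get
the smooth Hasse principle.

\begin{corollary}\label{cor:Hasse}
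Let $d\ge d_0$ and $\rho\ge1.841^d$. If $F$ has a nonsingular zero over $\R$
and over every $\Q_p$, then it has one over $\Q$.
\end{corollary}

Write $Z=\lfloor X^{1-1/d}\rfloor$, and define the exponential sum and the
minor arcs by
\begin{gather*}
S(\alpha)=X^{-n}\sum_{y\in\Z^n}w(y/X)e(\alpha F(y)),\\
\mathfrak m=\{\alpha\in\R/\Z:\|q\alpha\|>X^{2-d}\text{ for all }1\le q\le Z\}.
\end{gather*}
We will see that $j$ differencing steps, along suitably chosen progressions,
dispose of all of $\mathfrak m$ except a set of measure at most $X^{d-2j+1}$.
The next theorem handles what is left.

\begin{theorem}\label{thm:small}
Let $\epsilon>0$, let $d$ be large in terms of $\epsilon$, and let
$1\le b\le d/2$ be an integer. Suppose that
$\rho\ge e^{\epsilon d}\binom{d+b}{d}$. Then every measurable
$\mathfrak B\subset\mathfrak m$ with $\meas\mathfrak B\le X^{b-d}$ satisfies
$$\int_{\mathfrak B}|S(\alpha)|\,d\alpha\lesssim X^{-d-1}.$$
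\end{theorem}

The two costs $2^j$ and $\binom{d+2(d-j)}{d}$ balance near $j=0.88d$, which
accounts for the number $1.841$. The constant $d_0$ is large, and we have not
computed it. The bound is still exponential, whereas a number of variables
linear in $d$ is expected to suffice for nonsingular forms.

Here is the idea behind Theorem \ref{thm:small}. We average over shifts
$y\mapsto y+z_1v_1+\cdots+z_rv_r$ in a few fixed directions. A mean square
estimate shows that few polynomials in $z$ give a large average. We must then
show that the restrictions of $F$ do not concentrate on a sparse set of
polynomials. Suppose that they do, for $y$ in a set $\Omega$, and add one
more direction. Either $\Omega$ grows by a factor of almost $X$, which can
happen only so often, or it contains many collinear points. In the second
case, interpolation multiplies the exponent of concentration by about
$\sqrt d$. After $o(d)$ steps of this kind, that exponent is impossibly large.

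The rest of the introduction covers notation, earlier work and an application
to definite forms. Section \ref{sec:deduce} states the differencing estimate
and derives Theorem \ref{thm:main} from it and Theorem \ref{thm:small}. These
two inputs are proved in Sections \ref{sec:diff} and \ref{sec:small}.
Section \ref{sec:cor} treats the corollaries.

\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if
$A\lesssim B\lesssim A$. Constants may depend on the forms, the weights and
other fixed data, but not on $X$, which is always large. A quantity is
\emph{negligible} if it is $O(X^{-A})$ for every $A$. We use
$e(\theta)=e^{2\pi i\theta}$, $\|\cdot\|$ for the distance to the nearest
integer, $|\cdot|$ for the maximum norm, $\#$ for cardinality and $\E$ for an
average. Also, $\Delta_hG(y)=G(y+h)-G(y)$, and $\partial_h$ is the derivative
along $h$.

\subsection{Previous Work}

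Birch's bound has been improved considerably for cubic forms
\cite{HB83,Hooley} and quartic forms \cite{MV}. In general degree, Browning
and Prendiville \cite{BP} replaced $(d-1)2^d$ by $(d-\frac12\sqrt d)2^d$, and
Diao and Wurzinger \cite{DW1,DW2} have recently gone further. See also Wang
\cite{Wang}, who counts friable solutions when $\rho\ge2^{d+1}-3$. As far as
we know, all earlier bounds for arbitrary forms over $\Q$ are at least of
order $2^d$. Over suitable function fields, where the minor arcs become
complete exponential sums, Hase-Liu \cite{HL} needs only quadratically many
variables.

Several of our tools have precedents. Differencing along the factors of a
modulus was brought to hypersurfaces by Heath-Brown \cite{HB94} and iterated
by Marmon \cite{Marmon}. Covering most of the circle by arcs with convenient
denominators is Jutila's idea \cite{Jutila}. Passing from a single sum to a
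mean value by shifting the variable goes back to Vinogradov. Lemma
\ref{lem:sublevel} is a crude but uniform relative of the bounds for log
canonical thresholds in \cite{dFEM}, and the determinant in its proof is the
one used to study transfinite diameters of preimages \cite{DR}. Gaining a
fixed factor from each new direction, as in Lemma \ref{lem:amplify}, is
reminiscent of Bourgain's induction for $(n,k)$-Besicovitch sets
\cite{Bourgain}. We also need estimates for very large systems of forms, with
a number of variables linear in the size of the system. Results of that kind
originate with Rydin Myerson \cite{RM}, though our proof is different.

\subsection{Applications}

The uniformity in $\nu$ gives the analogue of the asymptotic formula in
Waring's problem.

\begin{corollary}\label{cor:definite}
Let $F$ be positive definite, with $d\ge d_0$ and $\rho\ge1.841^d$. The
number of $y\in\Z^n$ with $F(y)=\nu\ge1$ is
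$$\frac nd\meas\{y\in\R^n:F(y)\le1\}\,\mathfrak S(\nu)\,\nu^{n/d-1}
+O(\nu^{(n-1)/d-1}).$$
\end{corollary}

\subsection{Declarations}

\noindent{\it Use of AI}. The arguments and the text of this note were
produced by an AI system.

\section{Proof of Theorem \ref{thm:main} from Theorem \ref{thm:small}}
\label{sec:deduce}

We will also need the differencing estimate for systems, so we state it in
that form. Let $\bG=(G_\mu)$ be a finite family of integral forms in $n$
variables, of degrees $1\le l_\mu\le d$. Call $\bG$ \emph{regular} if, for
every nontrivial complex linear combination $G$ of members of one degree, the
set $\{\nabla G=0\}$ is empty or has codimension at least $\rho/2$. The
single form $F$ is a regular family.

\begin{proposition}\label{prop:diff}
Let $k\ge1$, and let $\bG$ be regular with all $l_\mu\ge k+2$. Let $q$ be a
product of $k$ integers from $[1,2Z]$, let $\ba$ be an integer vector with
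$\gcd(\ba,q)=1$, and let $\beta$ be a real vector with $q|\beta|\le X^k$.
Then, uniformly over real polynomials $g$ of degree at most $k+1$,
\begin{multline*}
X^{-n}\sum_yw(y/X)\,
e\Big(\frac{\ba\cdot\bG(y)}q+\beta\cdot\bG(y/X)+g(y)\Big)\\
\lesssim\min\big(X,\max(q,|\beta|)\big)^{-\rho/(100d^32^k)}.
\end{multline*}
\end{proposition}

Note that a divisor of a product of $k$ integers from $[1,2Z]$ is again such
a product. Now assume $\rho\ge1.841^d$, with $d$ large. We start from
$$R(X;\nu)=X^n\int_0^1S(\alpha)e(-\alpha\nu)\,d\alpha.$$

The complement of $\mathfrak m$ is the disjoint union of the arcs
$\alpha=a/q+\beta X^{-d}$ with $(a,q)=1$, $q\le Z$ and $q|\beta|\le X^2$. On
them, Proposition \ref{prop:diff} with $k=2$ gives
$S(\alpha)\lesssim\max(q,|\beta|)^{-50}$. So the part with
$\max(q,|\beta|)>X^{1/10}$ contributes $O(X^{-d-1})$ to the integral. On the
remaining part, Poisson summation gives $S(\alpha)=S_{q,a}I(\beta)$ up to a
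negligible error. By Lemma \ref{lem:local} below, with $m=0$, we have
$S_{q,a}\lesssim q^{-50}$ and $I(\beta)\lesssim(1+|\beta|)^{-50}$. We may
therefore complete the sum over $q$ and the integral over $\beta$, and this
produces the main term. It remains to prove
\begin{equation}\label{eq:minor}
\int_{\mathfrak m}|S(\alpha)|\,d\alpha\lesssim X^{-d-1}.
\end{equation}

Put $j=\lceil0.88d\rceil$ and $L=X^{d-j}$. Let $\mathfrak B$ be the set of
$\alpha\in\mathfrak m$ such that $\|z_1\cdots z_j\alpha\|>1/L$ for all
integers $z_i\in[1,Z]$. If $\alpha\in\mathfrak m\setminus\mathfrak B$, then
$\alpha=a/q+\beta X^{-d}$ with $(a,q)=1$, $q$ dividing some $z_1\cdots z_j$,
and $q|\beta|\le X^j$. Moreover $\max(q,|\beta|)>Z$, since
$\alpha\in\mathfrak m$. As $2^{0.88}<1.8404$, we have $\rho\ge200d^42^j$, and
Proposition \ref{prop:diff} gives
$S(\alpha)\lesssim Z^{-2d}\lesssim X^{-d-1}$.

To measure $\mathfrak B$, let $\phi(\theta)=L\max(0,1-L\|\theta\|)$. Then
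$\widehat\phi(0)=1$ and $\widehat\phi(h)\lesssim\min(1,L^2/h^2)$. The
function $\sum_z\phi(z_1\cdots z_j\alpha)$ has mean $Z^j$ and vanishes on
$\mathfrak B$. By Parseval's identity, Cauchy--Schwarz and the divisor bound,
for every $\eta>0$,
$$Z^{2j}\meas\mathfrak B\le\sum_{m\ne0}
\Big|\sum_{hz_1\cdots z_j=m}\widehat\phi(h)\Big|^2\lesssim X^\eta LZ^j.$$
Hence $\meas\mathfrak B\le X^{b-d}$, where $b=2(d-j)+1\le0.24d+1$. Finally,
$$\binom{d+b}d\le(d+1)\Big(\frac{1.24^{1.24}}{0.24^{0.24}}\Big)^d
\le(d+1)\,1.84^d.$$
So Theorem \ref{thm:small} applies with $\epsilon=10^{-4}$, and
\eqref{eq:minor} follows. \qed

\section{Proof of Proposition \ref{prop:diff}}\label{sec:diff}

For $m\ge0$ and a form $G$ of degree $l>m$, set
$$G^\lambda(y,h)=(\lambda_1\cdots\lambda_m)^{-1}
\Delta_{\lambda_1h_1}\cdots\Delta_{\lambda_mh_m}G(y),$$
with $G^\lambda=G$ if $m=0$. This is a polynomial in the scalars $\lambda_i$
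and a form of degree $l$ in $(y,h_1,\ldots,h_m)$. It is integral if $G$ is.
It has degree at most $l-m$ in $y$, and its part of that degree is
$\partial_{h_1}\cdots\partial_{h_m}G(y)$.

We use two standard facts. A regular family remains regular over
$\overline{\mathbb F}_p$ for all large $p$. Also, the codimension of a cone
is at least the codimension, within any linear subspace, of its intersection
with that subspace.

\subsection{Sublevel sets}

Let $K$ be $\R$ or $\Q_p$. Correspondingly, let $\cO$ be a fixed bounded
interval or $\Z_p$.

\begin{lemma}\label{lem:sublevel}
Let $\bG$ be regular with all $l_\mu\ge\max(2,m+1)$. Let $\lambda\in\cO^m$
and $\xi\in K^n$, and let $\alpha$ be a vector over $K$ with
$Q=|\alpha|\ge1$. For fixed $C$,
$$\meas\{(y,h)\in\cO^{(m+1)n}:
|\nabla_y(\alpha\cdot\bG^\lambda)-\xi|\le CQ^{2/3}\}
\lesssim Q^{-\rho/(24d^2)},$$
uniformly in $\lambda,\xi,\alpha$ and $p$.
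\end{lemma}

\begin{proof}
Let $G$ be a combination of the members of degree $l$, with coefficient
vector of norm $1$. Let $g$ be $\nabla G$ plus any vector of polynomials over
$K$ of degree less than $\ell=l-1$. We first show that
\begin{equation}\label{eq:sub}
\meas\{y\in\cO^n:|g(y)|\le\eta\}\lesssim\eta^{\rho/(8d)}\qquad(0<\eta\le1).
\end{equation}

Put $k=\lceil\rho/2\rceil$. Choose a $k$-dimensional subspace, and $k$ linear
combinations $\bar g_1,\ldots,\bar g_k$ of the components of $\nabla G$ which
have no common nonzero zero on it over $\overline K$. By Fubini's theorem, we
may work on one translate of this subspace. Thus we must bound the measure of
a bounded set $\Sigma\subset K^k$ on which $|g_i|\lesssim\eta$, where $g_i$
has leading form $\bar g_i$. We may assume $\meas\Sigma>0$.

The $\bar g_i$ form a regular sequence. So $K[y_1,\ldots,y_k]$ is free over
$K[\bar g]$, with a basis of monomials $y^\beta$ of degree at most $k\ell$.
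Let $N=2\ell(k+1)$. The products $y^\beta g^\gamma$ of degree at most $N$
form a basis of the polynomials of degree at most $N$. The transition matrix
from the monomial basis is block triangular, so its determinant $\delta\ne0$
is an integral polynomial in the coefficients of $\bar g$ alone.

We can arrange that $|\delta|\gtrsim1$, with all coordinate changes and their
inverses bounded. For a fixed $K$, one set of choices works on a
neighbourhood of $G$, and the unit sphere is compact. For large $p$, make the
choices over $\mathbb F_p$ and lift them, so that $\delta$ is a unit.

Let $U$ be the sum of the degrees of all monomials of degree at most $N$.
Their average degree is $Nk/(k+1)=2k\ell$. Hence our basis contains at least
$U/(2\ell)$ factors $g_i$ in total. If $V$ is the determinant obtained by
evaluating the monomials at $\binom{N+k}k$ points of $\Sigma$, it follows
that
\begin{equation}\label{eq:V}
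|V|\lesssim\eta^{U/(2\ell)}.
\end{equation}

We choose the points at random. Let $Y$ be uniform on $\Sigma$. For
$c=1,\ldots,k$ and each $(i_1,\ldots,i_{c-1})$, let $x_{i_1\ldots i_{c-1}j}$,
$0\le j\le N$, be independent samples of $Y_c$, conditioned on
$(Y_1,\ldots,Y_{c-1})=(x_{i_1},\ldots,x_{i_1\ldots i_{c-1}})$. For
$i_1+\cdots+i_k\le N$, define
$$P_i=(x_{i_1},x_{i_1i_2},\ldots,x_{i_1\ldots i_k}),\qquad
N_i(y)=\prod_{c=1}^k\prod_{j<i_c}(y_c-x_{i_1\ldots i_{c-1}j}).$$
Almost surely $P_i\in\Sigma$. The polynomial $N_i$ is $y^i$ plus terms of
lower degree, and it vanishes at $P_{i'}$ whenever $i'$ precedes $i$
lexicographically. Hence $V=\pm\prod_iN_i(P_i)$.

Let $\mathsf h_c$ be the differential entropy of $Y_c$ given
$Y_1,\ldots,Y_{c-1}$, so that $\sum_c\mathsf h_c=\log\meas\Sigma$. Let $x,x'$
be two conditionally independent copies of $Y_c$. The function
$|x-x'|^{-1/2}$ has integral $O(1)$ over the range of $x$, uniformly in $p$.
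Gibbs' inequality therefore gives
$\mathsf h_c\le\frac12\E\log|x-x'|+O(1)$. For each $c$, the product for $V$
has $U/k$ factors of this type, so
$$\E\log|V|\ge\frac{2U}k\log\meas\Sigma-O(1).$$
Comparing with \eqref{eq:V} gives $\meas\Sigma\lesssim\eta^{k/(4\ell)}$,
which proves \eqref{eq:sub}.

Now let $Q_l$ be the norm of the part of $\alpha$ belonging to degree $l$.
Take the largest $l$ with $Q_l\ge Q^{1-(l-1)/(3d)}$. Then $Q^{2/3}$ and all
$Q_{l'}$ with $l'>l$ are at most $Q_lQ^{-1/(3d)}$. We may thus discard the
forms of degree greater than $l$, replacing the threshold $CQ^{2/3}$ by
$O(Q_lQ^{-1/(3d)})$. For any form $G$ of degree $l$, homogeneity gives
$$(\nabla_yG^\lambda)(y,cy,\ldots,cy)=\Phi(c)\nabla G(y),$$
where $\Phi$ is a polynomial of degree less than $d$ whose $c^m$ coefficient
is $(l-1)\cdots(l-m)\ne0$. By interpolation, $|\Phi(c)|\gtrsim1$ for some
$c\in\{1,\ldots,d\}$. Substitute $h_i=cy+h_i'$, fix $h'$, and apply
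\eqref{eq:sub} in $y$ with $\eta\lesssim Q^{-1/(3d)}$.
\end{proof}

\subsection{Complete sums and integrals}

Put $\sigma=\rho/(25d^2)$.

\begin{lemma}\label{lem:local}
Let $\bG$ be regular with all $l_\mu\ge\max(2,m+1)$.

\emph{(a)} Let $\gcd(\ba,q)=1$, $\lambda\in\Z^m$ and $\xi\in\Z^n$. Let $h$
range over a cube in $\Z^{mn}$ with $H$ points on each side. If $q\mid H$, or
if $q$ is prime, then
$$\E_h\Big|\E_{y\bmod q}\,
e\Big(\frac{\ba\cdot\bG^\lambda(y,h)-\xi\cdot y}q\Big)\Big|
\lesssim\min(q,H)^{-\sigma}.$$

\emph{(b)} Let $\beta,\lambda,\xi$ be real, with $T=|\beta|\gtrsim1$ and
$|\lambda|\le2$. Let $h_i$ range over $H_i^{-1}\Z^n\cap[-1,1]^n$, for
integers $H_i\gtrsim T$. If the smooth weights $w_h$ have uniformly bounded
supports and derivatives, then
$$\E_h\Big|\int w_h(y)\,e(\beta\cdot\bG^\lambda(y,h)-\xi\cdot y)\,dy\Big|
\lesssim T^{-\sigma}.$$
\end{lemma}

\begin{proof}
(a) By the Chinese remainder theorem and the divisor bound, it suffices to
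treat $q=p^s$ with the exponent $\rho/(24d^2)$. If $s\ge2$, average over
classes of $y$ modulo $p^{\lceil s/2\rceil}$. Only those $y$ survive for
which $\nabla_y(\ba\cdot\bG^\lambda)\equiv\xi\pmod{p^{\lfloor s/2\rfloor}}$.
Since $\lceil s/2\rceil\le2s/3$, Lemma \ref{lem:sublevel} applies with
$\alpha=\ba/q$ and $\xi/q$ in place of $\xi$.

If $s=1$, we may assume that $p$ is large. Let $G$ be the leading form of
$\ba\cdot\bG$ modulo $p$. The cone of $(y,h)$ with
$\nabla\partial_{h_1}\cdots\partial_{h_m}G(y)=0$ has codimension at least
$\rho/2$, as one sees by setting all $h_i=y$. So the form
$\partial_{h_1}\cdots\partial_{h_m}G$ has singular locus of codimension at
least $\rho/4$, unless $h$ lies in a variety of bounded degree and
codimension at least $\rho/4$. Such a variety contains a proportion
$O(\min(p,H)^{-\rho/4})$ of the cube.

For the other $h$, Bertini's theorem gives an $\mathbb F_p$-subspace of
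dimension at least $\rho/4$ on which this form is nonsingular. Deligne
\cite[Th\'eor\`eme 8.4]{Deligne} proved that
$|\sum_ye(g(y)/p)|\le(\ell-1)^kp^{k/2}$ when
$g\in\mathbb F_p[y_1,\ldots,y_k]$ has degree $\ell$ prime to $p$ and
nonsingular leading form. Applied on each coset of the subspace, this bounds
the average over $y$ by $O(p^{-\rho/8})$.

(b) Take a partition of unity in $y$ at scale $T^{-1/2}$. The gradient of the
phase varies by $O(T^{1/2})$ on each piece. By integration by parts, the
pieces on which it somewhere exceeds $T^{2/3}$ contribute $O(T^{-\sigma})$ in
total. The others are bounded by the measure of the set of $y$ where it is at
most $T^{2/3}$. Moving $h$ within a lattice cell changes the gradient by
$O(1)$, so Lemma \ref{lem:sublevel} bounds the average of this measure.
\end{proof}

\subsection{Differencing}

Write $q=z_1\cdots z_k$ with $z_i\le2Z$. Set $m=k+1$, $z_m=1$, $T=|\beta|$
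and $H=\lfloor X^{1/d}\rfloor$. Let $\mathcal S$ be the normalized sum in
Proposition \ref{prop:diff}, and let $f$ be its phase. If $\lambda_i,H_i$ are
positive integers with $\lambda_iH_i\le2X$, then $m$ applications of van der
Corput's inequality give
\begin{equation}\label{eq:vdc}
|\mathcal S|^{2^m}\lesssim\E_{|h_i|\le H_i}\Big|X^{-n}\sum_yw_h(y/X)\,
e(\Delta_{\lambda_1h_1}\cdots\Delta_{\lambda_mh_m}f(y))\Big|,
\end{equation}
where $w_h$ is a product of translates of $w$ and $\overline w$. The
polynomial $g$ now contributes a constant. The term $\beta\cdot\bG(y/X)$
becomes
\begin{equation}\label{eq:real}
\lambda_1'\cdots\lambda_m'\,
\beta\cdot\bG^{\lambda'}(y/X,h_1/H_1,\ldots,h_m/H_m),\qquad
\lambda_i'=\lambda_iH_i/X.
\end{equation}
If $\lambda_i\le z_i$ and $H_i=H$ for all $i$, then
\begin{equation}\label{eq:flat}
\lambda_1'\cdots\lambda_m'T\le qT(H/X)^{k+1}\le H^{k+1}/X\le1.
\end{equation}

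Suppose first that $q\ge T$. If $q$ has a prime factor greater than
$H^{1/2}$, call it $q_0$. Otherwise let $q_0$ be the largest divisor of $q$
not exceeding $H$. In both cases $\min(q,H^{1/2})\le q_0\le2Z$. Choose
$\lambda_i\mid z_i$ with product $q/q_0$, and take $H_i=H$. By
\eqref{eq:flat}, the exponential of \eqref{eq:real} can be absorbed into the
weight. The remaining phase is $\ba\cdot\bG^\lambda(y,h)/q_0$. Poisson
summation bounds the inner expression in \eqref{eq:vdc} by a constant times
the complete average modulo $q_0$, plus a negligible error. If $q_0\le H$,
enlarge the cube of $h$ by a bounded factor so that $q_0$ divides its side.
Lemma \ref{lem:local}(a) then gives
$|\mathcal S|^{2^m}\lesssim\min(q,H^{1/2})^{-\sigma}$.

Suppose instead that $T>q$. Take $\lambda_i=z_i$, which makes the rational
part of the phase an integer. As the $H_i$ increase one step at a time from
$H$ to $\lfloor2X/z_i\rfloor$, the quantity
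$T_0=\lambda_1'\cdots\lambda_m'T$ goes from at most $1$ to at least $T$. So
we can arrange that $T_0\sim\min(T,H)$. The sum over $y$ then differs
negligibly from the corresponding integral, and Lemma \ref{lem:local}(b)
gives $|\mathcal S|^{2^m}\lesssim\min(T,H)^{-\sigma}$.

In both cases $|\mathcal S|^{2^{k+1}}\lesssim\min(X,\max(q,T))^{-\sigma/(2d)}$,
as required. \qed

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

\subsection{The directions}

Put
$$u=\lceil\sqrt d\,\rceil,\qquad J=b+\lceil6d/\log d\rceil\le d.$$
For a multi-index $\mu$, let $l_\mu=d-\sum_i\mu_i$. Let $\cI_r$ be the set of
$\mu\in\Z_{\ge0}^r$ with $l_\mu\ge1$. We regard $\cI_r$ as a subset of
$\cI_{r+1}$ by appending a zero. All the indices that we use belong to
$$\cJ=\Big\{\mu\in\cI_{J+d^2}:\sum_{i>J}\mu_i\le u\Big\}.$$
We have
$$\#\cJ\le\binom{d+J}d(d^2+1)^u\le\binom{d+b}d\binom{d+J-b}d(d^2+1)^u
=\binom{d+b}de^{o(d)}.$$
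So the hypothesis of the theorem gives
\begin{equation}\label{eq:rho}
\rho\ge800\,d^5\,2^u\,\#\cJ.
\end{equation}
Given vectors $v_1,\ldots,v_{J+d^2}$, let $F_\mu(y)$ be the coefficient of
$z^\mu$ in $F(y+\sum_iz_iv_i)$. It is a form of degree $l_\mu$.

\begin{lemma}\label{lem:directions}
There are nonzero $v_i\in\Z^n$ for which $(F_\mu)_{\mu\in\cJ}$ is regular.
\end{lemma}

\begin{proof}
Fix $l$ and a nonzero vector $c$ indexed by the $\mu\in\cJ$ with $l_\mu=l$.
The equations $\sum c_\mu\nabla F_\mu(y)=0$ define a cone in the variables
$(y,v)$. On the subspace $v_i=t_iy$, the left side is $\nabla F(y)$ times a
nonzero polynomial in $t$. Taking $t$ general, we see that the cone has
codimension at least $\rho$. The union of these cones over $c$ therefore has
codimension at least $\rho-\#\cJ\ge\rho/2$. For $v$ in a nonempty Zariski
open set, the fibre of this union over $v$ is empty or has codimension at
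least $\rho/2$ in $\C^n$. Now intersect over $l$, and use that integer points
are Zariski dense.
\end{proof}

Fix such $v_i$, independently of $X$. For $\cI\subset\cJ$ and a finite set
$\cE\subset\Z^{\cI}$, write
$$\bF_\cI=(F_\mu)_{\mu\in\cI},\qquad W(\cI)=\sum_{\mu\in\cI}l_\mu,\qquad
\dens\cE=X^{-W(\cI)}\#\cE.$$
When $|y|\lesssim X$, the vector $\bF_\cI(y)$ lies in a box with
$O(X^{W(\cI)})$ points, and $\dens$ measures density in that box. The
following proposition says that the restrictions of $F$ cannot concentrate.

\begin{proposition}\label{prop:spread}
Let $r\ge0$ and $A\ge1$ satisfy $r+A\le J-5d/\log d$, and let $C$ be fixed.
Every $\Omega\subset\Z^n\cap[-CX,CX]^n$ satisfies
$$X^{-n}\#\Omega\lesssim X^{u+12}\dens\bF_{\cI_r}(\Omega)+X^{-A}.$$
\end{proposition}

We first show how this implies the theorem.

\subsection{Averaging over shifts}

Choose $\zeta(\alpha)$ of modulus $1$ with $\zeta S=|S|$, and put
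$$\psi(m)=X^d\int_{\mathfrak B}\zeta(\alpha)e(\alpha m)\,d\alpha,\qquad
f_0(y)=w(y/X)\psi(F(y)).$$
Then $|\psi|\le X^b$. Define $f_r(y)=\E_{1\le z\le Z}f_{r-1}(y+zv_r)$. For
every $r\le J$,
\begin{equation}\label{eq:shift}
X^d\int_{\mathfrak B}|S(\alpha)|\,d\alpha=X^{-n}\sum_yf_r(y).
\end{equation}
Let $s=b+u+15$ and $t_r=X^{s-r}$, and let $\Omega_r=\{y:|f_r(y)|>t_r\}$. We
claim that
\begin{equation}\label{eq:level}
X^{-n}\#\Omega_r\lesssim X^{-2}t_r^{-1}\qquad(1\le r\le s+1).
\end{equation}

For $c\in\Z^{\cI_r}$ and a multi-index $\gamma$, set
$$M_\gamma(c)=\E_{z\in\{1,\ldots,Z\}^r}\,(z/Z)^\gamma\,
\psi\Big(F\Big(\sum_iz_iv_i\Big)+\sum_{\mu\in\cI_r}c_\mu z^\mu\Big).$$
Expand $w((y+\sum z_iv_i)/X)$ in powers of $z/Z$ to order $d^2$. The
coefficients are $O(1)$, and the remainder changes $f_r(y)$ by
$O(X^{b-d})=o(t_r)$. So each $y\in\Omega_r$ has
$|M_\gamma(\bF_{\cI_r}(y))|\gtrsim t_r$ for one of $O(1)$ indices $\gamma$.

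We now sum $|M_\gamma(c)|^2$ over a box $|c_\mu|\le CX^{l_\mu}$, with
$C\ge1$. Here and below, $\varphi\ge0$ is a Schwartz function with
$\varphi\ge1$ on $[-1,1]$ and $\widehat\varphi$ supported in $[-1,1]$. Fix
the coefficients $c_\mu$ of the nonlinear monomials. Sum the constant
coefficient over all of $\Z$ using Parseval's identity, which gives $X^{2d}$
times an integral over $\alpha\in\mathfrak B$. Expand the square as a double
average over $z,z'$, and sum the coefficient $c_i$ of $z_i$ with the weight
$\varphi(c_i/(CX^{d-1}))$. This sum is $O(X^{d-1})$, and it vanishes unless
$\|\alpha(z_i-z_i')\|\le X^{1-d}$. Since $\alpha\in\mathfrak m$, only $z=z'$
survives. Hence
$$X^{-W(\cI_r)}\sum_c|M_\gamma(c)|^2\lesssim X^dZ^{-r}\meas\mathfrak B
\lesssim X^{b+1-r}.$$
It follows that
$$\dens\bF_{\cI_r}(\Omega_r)\lesssim X^{b+1-r}t_r^{-2}=X^{-u-14}t_r^{-1}.$$
Proposition \ref{prop:spread} applies with $A=s-r+2$, because
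$s+2\le J-5d/\log d$ for large $d$. This gives \eqref{eq:level}.

Let $E_r(t)=X^{-n}\sum_y\max(0,|f_r(y)|-t)$. By convexity,
$E_r(t)\le E_{r-1}(t)$. Therefore
$$E_r(t_r)\le E_r(t_{r-1})+t_{r-1}X^{-n}\#\Omega_r
\le E_{r-1}(t_{r-1})+O(X^{-1}).$$
Since $E_0(t_0)=0$ and $t_{s+1}=X^{-1}$, we obtain
$X^{-n}\sum_y|f_{s+1}(y)|\lesssim X^{-1}$. By \eqref{eq:shift}, this is
Theorem \ref{thm:small}. The rest of the section proves Proposition
\ref{prop:spread}.

\subsection{Progressions of depth one}

For positive integers $k,D$, define the progression of \emph{depth} $k$
$$\Gamma_{k,D}=\{(Db_\mu)_{\mu\in\cI}:b_\mu\in\Z,\ |b_\mu|<X^{l_\mu-k}\}
\subset\Z^\cI.$$
The index set will be clear from the context. The coordinates with
$l_\mu\le k$ are zero. By tiling, any finite $\cE\subset\Z^\cI$ is covered by
$O(\#(\cE+\Gamma_{k,D})/\#\Gamma_{k,D})$ translates of $\Gamma_{k,D}$.

\begin{lemma}\label{lem:depthone}
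If $\cI\subset\cJ$, $D\le2Z$ and $c\in\Z^\cI$, then
$$\#\{|y|\le CX:\bF_\cI(y)\in c+\Gamma_{1,D}\}
\lesssim X^{n+1}\dens\Gamma_{1,D}.$$
\end{lemma}

\begin{proof}
Majorize the cube by a smooth weight $w_1\ge0$. For $l_\mu\ge2$, majorize the
$\mu$th factor of $\Gamma_{1,D}$ by $1_{D\mid x}\varphi(x/(DX^{l_\mu-1}))$.
By Fourier inversion, the count is
$O(X^n\#\Gamma_{1,D}\int|\mathcal S(\alpha)|\,d\alpha)$. Here
$$\mathcal S(\alpha)=X^{-n}\sum_yw_1(y/X)e(\alpha\cdot\bF_\cI(y)),$$
and we integrate over those $\alpha\in(\R/\Z)^\cI$ with
$\|D\alpha_\mu\|\le X^{1-l_\mu}$ for all $\mu$.

Let $\bG$ consist of the nonlinear forms in $\bF_\cI$, and let $M_1$ be the
number of linear ones. Modulo $1$, the phase is
$\ba\cdot\bG(y)/q+\beta\cdot\bG(y/X)+\theta\cdot y$, where $\gcd(\ba,q)=1$,
$q\mid D$ and $q|\beta|\le X$. Poisson summation gives
\begin{multline*}
\mathcal S(\alpha)=\sum_{\xi\in\Z^n}
\E_{y\bmod q}\,e\Big(\frac{\ba\cdot\bG(y)+\xi\cdot y}q\Big)\\
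\times\int w_1(y)\,e\big(\beta\cdot\bG(y)+X(\theta-\xi/q)\cdot y\big)\,dy.
\end{multline*}
Fix a small $\eta>0$, and put $\delta=q(1+|\beta|)X^{\eta-1}\le2X^\eta$. The
terms with $|q\theta-\xi|>\delta$ are negligible in total. There are
$O(X^{n\eta})$ others, each $O(q^{-\sigma}(1+|\beta|)^{-\sigma})$ by Lemma
\ref{lem:local} with $m=0$. The linear forms are linearly independent, so
such terms exist only for a set of linear frequencies of measure
$O(\delta^{M_1})$. Thus
$$\int|\mathcal S(\alpha)|\,d\alpha\lesssim X^{O(\eta)-W(\cI)}
\sum_qq^{\#\cI-\sigma}\int(1+|\beta|)^{M_1-\sigma}\,d\beta
\lesssim X^{1-W(\cI)},$$
since $\sigma\ge\#\cJ+2$ by \eqref{eq:rho}.
\end{proof}

We will need to impose mild conditions on some of the forms. A \emph{window}
consists of a set $\cH\subset\cJ$ of indices with $l_\mu\ge2$, a vector
$c\in\Z^\cH$, and a positive integer $q\le B$, where $B=X^{1/(2d)}$. Given a
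window and a constant $C\ge1$, let $Y_C$ be the set of $y\in\Z^n$ such that
$|y|\le CX$ and
$$F_\mu(y)\equiv c_\mu\pmod q,\qquad|F_\mu(y)-c_\mu|\le CX^{l_\mu}/B
\qquad(\mu\in\cH).$$
For $\Omega\subset Y_C$, define its \emph{mass}
$$\PP(\Omega)=(qB)^{\#\cH}X^{-n}\#\Omega.$$
The \emph{trivial window} has $\cH=\emptyset$ and $q=1$. All estimates below
are uniform in the window, but may depend on $C$.

Suppose that $q\mid D$ and $D\le2Z$. Then $\bF_\cH(Y_C)$ is covered by
$O((X/(qB))^{\#\cH})$ translates of $\Gamma_{1,D}\subset\Z^\cH$, each of
density $O(X^{-\#\cH})$. If $\cK\subset\cJ$ is disjoint from $\cH$, Lemma
\ref{lem:depthone} for $\cH\cup\cK$ therefore gives
\begin{equation}\label{eq:window}
\PP(\Omega)\lesssim X\dens(\bF_\cK(\Omega)+\Gamma_{1,D})
\qquad(\Omega\subset Y_C).
\end{equation}
Taking $\cK=\emptyset$ and $D=q$, we get $\PP(Y_C)\lesssim X$.

\subsection{Amplification}

The next lemma removes the progression from estimates such as
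\eqref{eq:window}, at the price of additional directions. Given
$\cK_0\subset\cI_r$, define
$$\cK_{j+1}=\{(\mu,i):\mu\in\cK_j,\ 0\le i<l_\mu\}\subset\cI_{r+j+1}.$$

\begin{lemma}\label{lem:amplify}
Fix a window, an integer $t\ge2$, and numbers $a\ge0$ and $1\le A\le3d$. Let
$N$ be an integer with $r+N\le J+d^2$, $\cK_N\subset\cJ$ and
$t^{N-A-10}\ge W(\cK_N)$. Suppose that
\begin{equation}\label{eq:hyp}
\PP(\Omega)\lesssim X^a\dens(\bF_{\cK_j}(\Omega)+\Gamma_{k,D})+X^{-A-t}
\end{equation}
for every $C$ and $\Omega\subset Y_C$, whenever $j<N$, $1\le k<t$, and $D$ is
a product of $k$ multiples of $q$ from $[1,2Z]$. Then, for every $C$ and
$\Omega\subset Y_C$,
$$\PP(\Omega)\lesssim X^{a+t+4}\dens\bF_{\cK_0}(\Omega)+X^{-A}.$$
\end{lemma}

\begin{proof}
We construct nonempty sets $\Omega_j\subset Y_{C_j}$, with $C_j=O(1)$, and
follow the numbers $x_j$ defined by
$$\PP(\Omega_j)=X^{x_j}\dens\bF_{\cK_j}(\Omega_j).$$
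Put $x_*=a+t+2$. If the conclusion fails, then for arbitrarily large $X$ we
can start with $\PP(\Omega_0)\ge X^{-A}$ and $x_0\ge x_*+2$. Suppose that
$\Omega_j$ has been constructed, with $j<N$ and
$\PP(\Omega_j)\gtrsim X^{-A}$. Write $\cE=\bF_{\cK_j}(\Omega_j)$ and
$\tau=X^{a+t-x_j}$.

\smallskip
\emph{Step 1: removing crowded points.}
Let $\Gamma=\Gamma_{k,D}$ be as in \eqref{eq:hyp}. Let $\cE_\Gamma$ be the
set of points of $\cE$ that lie in a translate of $\Gamma$ containing at
least $\tau\#\Gamma$ points of $\cE$. For each $c\in\cE_\Gamma+\Gamma$, the
set $c+\Gamma+\Gamma+\Gamma$ contains at least $\tau\#\Gamma$ points of
$\cE$. Since $\#(\Gamma+\Gamma+\Gamma)\lesssim\#\Gamma$, double counting
gives $\#(\cE_\Gamma+\Gamma)\lesssim\tau^{-1}\#\cE$. By \eqref{eq:hyp}, the
points of $\Omega_j$ that map into $\cE_\Gamma$ have mass
$O(X^{-t}\PP(\Omega_j))$.

There are $O(X^{t-1})$ choices of $\Gamma$. Removing all these points leaves
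a set $\Omega'$ with $\PP(\Omega')\ge\frac12\PP(\Omega_j)$. Its image $\cE'$
meets every translate of every such $\Gamma$ in fewer than $\tau\#\Gamma$
points.

\smallskip
\emph{Step 2: interpolation.}
Let $v=v_{r+j+1}$ and $P_y(z)=\bF_{\cK_j}(y+zv)$. The $\mu$th coordinate of
$P_y$ has degree at most $l_\mu$. Its coefficient of $z^i$ is
$F_{(\mu,i)}(y)$ if $i<l_\mu$, and is independent of $y$ if $i=l_\mu$. So the
curve $P_y$ and the vector $\bF_{\cK_{j+1}}(y)$ determine each other.

Let $1\le m\le t$, and let $z_0,\ldots,z_{m-1}$ be distinct multiples of $q$
in $[-Z,Z]$. We claim that, for any fixed $C$,
\begin{equation}\label{eq:interp}
\dens\{\bF_{\cK_{j+1}}(y):|y|\le CX,\ P_y(z_k)\in\cE'\text{ for }k<m\}
\lesssim\tau^{m-1}\dens\cE.
\end{equation}
Put $z_k=0$ for $k\ge m$, and write
$$P_y(z)=\sum_{k\ge0}\mathbf b_k\prod_{i<k}(z-z_i).$$
The $\mu$th coordinate of $\mathbf b_k$ is an integer of size
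$O(X^{l_\mu-k})$ if $k<l_\mu$, and is independent of $y$ otherwise. So
$\mathbf b_k$ takes $O(n_k)$ values, where
$$n_k=\prod_{\mu\in\cK_j,\ l_\mu>k}X^{l_\mu-k},\qquad
\prod_{k\ge0}n_k=X^{W(\cK_{j+1})}.$$
Now impose the conditions in \eqref{eq:interp}. There are at most
$n_0\dens\cE$ choices for $\mathbf b_0=P_y(z_0)$. Let $1\le k<m$ and
$D=\prod_{i<k}|z_k-z_i|$. Once $\mathbf b_0,\ldots,\mathbf b_{k-1}$ are
chosen, $P_y(z_k)$ is a known vector plus or minus $D\mathbf b_k$. It is thus
confined to $O(1)$ translates of $\Gamma_{k,D}$. Since it lies in $\cE'$ and
$\#\Gamma_{k,D}\sim n_k$, there are $O(\tau n_k)$ choices for $\mathbf b_k$.
This proves \eqref{eq:interp}.

\smallskip
\emph{Step 3: the two cases.}
Let $L=\lfloor Z/q\rfloor\gtrsim X^{1-3/(2d)}$. Partition $\Z^n$ into
segments $\{y+iqv:0\le i<L\}$. Along a segment that meets $Y_{C_j}$, each
$F_\mu$ is constant modulo $q$ and varies by $O(ZX^{l_\mu-1})$. So the
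segment lies in $Y_{C_{j+1}}$ for a suitable $C_{j+1}$. Call a segment
\emph{rich} if it contains at least $t$ points of $\Omega'$.

Suppose that at most half of $\Omega'$ lies in rich segments. Let
$\Omega_{j+1}$ be the union of all segments that meet $\Omega'$. Then
$\PP(\Omega_{j+1})\gtrsim L\,\PP(\Omega_j)$. Applying \eqref{eq:interp} with
$m=1$, for $O(L)$ values of $z_0$, gives
$\dens\bF_{\cK_{j+1}}(\Omega_{j+1})\lesssim L\dens\cE$. Hence
$$x_{j+1}\ge x_j-o(1),$$
where $o(1)$ refers to $X\to\infty$.

Otherwise, let $\Omega_{j+1}$ be the part of $\Omega'$ in rich segments. Then
$\PP(\Omega_{j+1})\ge\frac14\PP(\Omega_j)$. Apply \eqref{eq:interp} with
$m=t$, for $O(X^t)$ choices of the $z_k$. We get
$x_{j+1}\ge x_j+(t-1)(x_j-a-t)-t-o(1)$. Since $2(t-1)\ge t$, this implies
$$x_{j+1}-x_*\ge t(x_j-x_*)-o(1).$$

Run the construction for $N$ steps. The mass starts at $X^{-A}$ or more and
is always $O(X)$. So the first case occurs at most
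$(A+1)/(1-\frac3{2d})+o(1)\le A+10$ times. Therefore
$$x_N\ge x_*+(2-o(1))\,t^{N-A-10}\ge4+W(\cK_N).$$
On the other hand, $\PP(\Omega_N)\lesssim X$, and a nonempty subset of
$\Z^{\cK_N}$ has density at least $X^{-W(\cK_N)}$. So
$x_N\le1+W(\cK_N)+o(1)$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spread}}

We use Lemma \ref{lem:amplify} twice. With $t=2$ it needs many new
directions, which we can afford only for forms of low degree. With $t=u$ it
needs few, but we must first verify \eqref{eq:hyp} at all depths $k<u$.

Fix $r\le J$ and $1\le k<u$. Split $\cI_r=\cL\cup\cH$, where $l_\mu\le k+1$
on $\cL$ and $l_\mu\ge k+2$ on $\cH$.

\smallskip
\emph{Step 1: the forms of low degree.}
Consider any window with index set $\cH$. Apply Lemma \ref{lem:amplify} with
$\cK_0=\cL$, $t=2$, $a=1$, $A=3d$ and $N=d^2$. The entries appended to an
index of $\cL$ have sum at most $k$, so $\cK_N\subset\cJ$. For large $d$, we
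have $W(\cK_N)\le d\,\#\cJ\le2^{d^2-3d-10}$. Each $\cK_j$ is disjoint from
$\cH$, so \eqref{eq:hyp} follows from \eqref{eq:window}. We conclude that
\begin{equation}\label{eq:low}
\PP(\Omega)\lesssim X^7\dens\bF_\cL(\Omega)+X^{-3d}\qquad(\Omega\subset Y_C).
\end{equation}

\smallskip
\emph{Step 2: progressions of depth $k$.}
Let $D$ be a product of $k$ integers from $[1,2Z]$. We show that every
$\Omega\subset\Z^n\cap[-CX,CX]^n$ satisfies
\begin{equation}\label{eq:depthk}
X^{-n}\#\Omega\lesssim X^8\dens\cE+X^{1-3d},\qquad
\cE=\bF_{\cI_r}(\Omega)+\Gamma_{k,D}.
\end{equation}
Note that $c_\mu=O(X^{l_\mu})$ for all $c\in\cE$. For $x\in\Z^\cH$, define
$$\kappa(x)=\prod_{\mu\in\cH}1_{D\mid x_\mu}\,X^{k-l_\mu}
\varphi\Big(\frac{x_\mu}{DX^{l_\mu-k}}\Big).$$
Let $w_1\ge0$ be a smooth, compactly supported majorant of $[-C,C]^n$. If
$y\in\Omega$, then $\cE$ contains $\bF_{\cI_r}(y)+\gamma$ for every
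$\gamma\in\Gamma_{k,D}$ supported on $\cH$. Hence
\begin{equation}\label{eq:kappa}
X^{-n}\#\Omega\lesssim\sum_{c\in\cE}X^{-n}
\sum_{y:\ \bF_\cL(y)=c_\cL}w_1(y/X)\,\kappa(\bF_\cH(y)-c_\cH).
\end{equation}
By Fourier inversion, $X^{W(\cH)}\kappa(x)$ equals
$$\sum_{q\mid D}\ \sum_{\substack{\ba\bmod q\\\gcd(\ba,q)=1}}
\int_{\R^\cH}e\Big(\frac{\ba\cdot x}q+\sum_\mu\frac{\beta_\mu x_\mu}{X^{l_\mu}}\Big)
\prod_\mu\widehat\varphi\Big(\frac{D\beta_\mu}{X^k}\Big)\,d\beta.$$
Let $\kappa_1$ be the part of $\kappa$ obtained by restricting to $q\le B$
and inserting $\chi(\beta/B)$, where $\chi\in C_c^\infty$ equals $1$ on
$[-1,1]^\cH$. Let $\kappa_2=\kappa-\kappa_1$.

The frequencies of $\kappa_2$ satisfy $\max(q,|\beta|)\ge B$ and
$q|\beta|\le X^k$, and their coefficients have total absolute mass $O(1)$.
Detect the condition $\bF_\cL(y)=c_\cL$ by orthogonality. This introduces a
phase of degree at most $k+1$, so Proposition \ref{prop:diff} applies with
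$\bG=\bF_\cH$. By \eqref{eq:rho}, the contribution of $\kappa_2$ to
\eqref{eq:kappa} is
$$\lesssim X^{W(\cI_r)}B^{-\rho/(100d^32^k)}
\le X^{d\#\cJ-4d\#\cJ}\le X^{-3d}.$$

For $\kappa_1$, M\"obius inversion bounds the sum over $\ba$ by
$\sum_{q'\mid q}(q')^{\#\cH}1_{q'\mid x}$. Since $BD\le X^k$, integration by
parts in $\beta$ then gives
$$|\kappa_1(x)|\lesssim BX^{-W(\cH)}\sum_{q\le B}(qB)^{\#\cH}\,1_{q\mid x}
\prod_{\mu\in\cH}\Big(1+\frac{B|x_\mu|}{X^{l_\mu}}\Big)^{-2}.$$
Fix $q$ and $c_\cH$, and put $x=\bF_\cH(y)-c_\cH$. On the support of
$w_1(y/X)$, the last two factors are majorized by a combination of indicator
functions of sets $Y_{C'}$, belonging to windows of modulus $q$, with
coefficients of sum $O(1)$. In each window, apply \eqref{eq:low} to the set
of $y$ with $(\bF_\cL(y),c_\cH)\in\cE$. Then sum over $q\le B$ and over the
$O(X^{W(\cH)})$ values of $c_\cH$. The contribution of $\kappa_1$ to
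\eqref{eq:kappa} is $O(B^2(X^7\dens\cE+X^{-3d}))$. This proves
\eqref{eq:depthk}.

\smallskip
\emph{Step 3: conclusion.}
Let $r$ and $A$ be as in Proposition \ref{prop:spread}. Apply Lemma
\ref{lem:amplify} in the trivial window, with $\cK_0=\cI_r$, $t=u$, $a=8$ and
$N=J-r$. Then $\cK_j=\cI_{r+j}$. Since $A+u\le3d-1$, the hypothesis
\eqref{eq:hyp} follows from \eqref{eq:depthk}. For large $d$,
$$u^{N-A-10}\ge u^{5d/\log d-10}\ge8^d\ge W(\cI_J).$$
The conclusion of the lemma is Proposition \ref{prop:spread}. This completes
the proof of Theorem \ref{thm:small}. \qed

\section{Proof of Corollaries \ref{cor:Hasse} and \ref{cor:definite}}
\label{sec:cor}

Since $I$ is integrable, $\mathfrak J$ is the continuous density of the image
of the measure $w(y)\,dy$ under $F$.

For Corollary \ref{cor:Hasse}, take $w\ge0$ positive at a nonsingular real
zero. Then $\mathfrak J(0)>0$ by the implicit function theorem. The series
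$\mathfrak S(0)$ is the absolutely convergent product of the $p$-adic
densities, each of which is positive by Hensel's lemma. So Theorem
\ref{thm:main} gives $R(X;0)\gtrsim X^{n-d}$. Only $O(X^{n-\rho})$ of the
points counted are singular, and $\rho>d$.

For Corollary \ref{cor:definite}, take $X=\nu^{1/d}$ and $w=1$ on
$\{F\le2\}$. By homogeneity, $\mathfrak J(1)=\frac nd\meas\{F\le1\}$, and the
formula is that of Theorem \ref{thm:main}. \qed

\end{document}
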